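\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cla}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\sM}{\mathscr M}
\newcommand{\se}{\mathsf e}
\newcommand{\be}{\overline{\mathsf e}}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
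\newcommand{\po}{\pi^{\mathrm o}}
\newcommand{\pc}{\pi^{\mathrm c}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Exponential localization on the 2D lattice at every disorder\\ and insulating annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Anderson model on $\Z^2$ has a basis of exponentially decaying eigenfunctions at every disorder strength, and that exponential dynamical localization holds on every compact set of energies avoiding the band edges. The single-site law may have any lower semicontinuous density of size $O((1+v^2)^{-1})$. This includes uniform laws, Gaussian laws, and Bernoulli laws smeared by an arbitrarily small amount. Earlier work \cite{OAI} obtained pure point spectral type for the uniform law, without exponential or dynamical bounds. We adopt its electrical network strategy. Our main contribution is a scale-invariant estimate on transmission through annuli, which we show implies exponential decay of the resolvent.
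\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result and background}
The planar Anderson model is the operator $H=-\Delta+V$ on $\ell^2(\Z^2)$. Here $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$, and the values $V_x$ are independent with a common density $\rho$. We assume only that
\begin{equation}\label{eq:ass}
\rho\text{ is lower semicontinuous},\qquad \sup_{v\in\R}\,(1+v^2)\rho(v)<\infty .
\end{equation}
This class is invariant under scaling, so the disorder may be arbitrarily weak. It contains the uniform and Gaussian laws. It also contains the convolution of any compactly supported law, Bernoulli for instance, with an arbitrarily narrow uniform law.

Let $U=\{\rho>0\}$ and $\mathcal O=(0,8)+U$. Almost surely the spectrum of $H$ is $\overline{\mathcal O}$. The set $\overline{\mathcal O}\setminus\mathcal O$ of band edges is discrete, because each component of $\mathcal O$ has length at least $8$.

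\begin{theorem}\label{thm:main}
Assume \eqref{eq:ass}. Almost surely, $\ell^2(\Z^2)$ has an orthonormal basis of exponentially decaying eigenfunctions of $H$. Moreover, for each compact $\mathcal K\subset\mathcal O$ there are $C,c>0$ such that
\begin{equation}\label{eq:dyn}
\E\Big[\sup_{t\in\R}\big|\langle\delta_x,e^{-itH}\one_{\mathcal K}(H)\delta_y\rangle\big|\Big]\le Ce^{-c|x-y|},\qquad\forall x,y\in\Z^2.
\end{equation}
\end{theorem}

If $U$ is a bounded interval, the same bound near the two ends of the spectrum is a classical consequence of Lifshitz tails (see \cite{ASFH,AW}). In that case \eqref{eq:dyn} therefore holds without the spectral projection.

The model goes back to Anderson \cite{And}. Abrahams, Anderson, Licciardello and Ramakrishnan \cite{AALR} predicted that in two dimensions every state is localized, however weak the disorder. The spectral form of this prediction is Problem 2 of Simon's list \cite{Sim}. In one dimension complete localization has long been known \cite{KS,CKM}. In higher dimensions, multi-scale analysis \cite{FS,FMSS} and the fractional moment method \cite{AM,ASFH} give exponential localization at large disorder or near band edges.

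For Bernoulli potentials, edge localization was proved by Bourgain and Kenig \cite{BK} in the continuum, by Ding and Smart \cite{DS} on $\Z^2$, by Li and Zhang \cite{LZ} on $\Z^3$, and by Li, Liu and Zhang \cite{LLZ} in every dimension. Li \cite{Li} treated large disorder on $\Z^2$, outside finitely many short intervals. Each of these proofs starts from a finite-volume resolvent estimate supplied by the band edge or by the large disorder. At weak disorder and in the bulk of the spectrum, such an initial estimate has been missing. Theorem \ref{thm:res} below provides one.

The closest earlier result is due to OpenAI \cite{OAI}: for the uniform law of any width, the spectrum on $\Z^2$ is almost surely pure point. That paper concludes with the Simon--Wolff argument, and asserts neither exponential decay of eigenfunctions nor dynamical localization. Theorem \ref{thm:main} gives both, for all densities satisfying \eqref{eq:ass}. The dimension is essential, since for $d\ge3$ and weak uniform disorder there is absolutely continuous spectrum \cite{OAI3}.

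Two questions are left open. Our proof uses the density throughout, so it does not cover the exact Bernoulli law. We also obtain no estimate of the localization length.

\subsection{An outline of the proof of the annulus estimate}
Put absorption of strength $1/R$ on two concentric rings of size $R$, and measure the transmission between them in Hilbert--Schmidt norm. Our annulus estimate, Theorem \ref{thm:ann}, says that this norm is small in probability over long ranges of scales $R$.

No rate of decay is needed, for a reason specific to the plane. Shifting the potential by $1/R$ on $R^2$ sites changes its law by a bounded amount, and averaging over that shift has the same effect as absorption of strength $1/R$. So the transmissions of successive annuli multiply, with a loss of only a constant per annulus. This gives decay of the resolvent by any prescribed power, which improves to exponential decay.

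The annulus estimate is proved in three steps.
\begin{enumerate}
\item Absorbing sites form an electrical network, whose conductances are squared scattering amplitudes. Replacing the absorption at one site by a real Cauchy variable does not increase the mean Dirichlet energy.
\item The true potential contains rare resonant cells, in which one site carries a nearly exact Cauchy variable. Let these sites absorb, and then restore their true values, keeping sparser and sparser cells absorbing. The energy of the coordinate functions is almost decreasing in this process, so it eventually stalls.
\item At a scale where it stalls, the coordinate functions are almost harmonic. Since annuli of large modulus have small capacity, a subharmonicity argument shows that this forces small transmission.
\end{enumerate}
This three-step plan comes from \cite{OAI}. So do the truncated Cauchy law, and the use of a first variation, a logarithmic test function, shifts of the potential and an analytic test in the last step. Lemmas \ref{lem:site} and \ref{lem:close} are variants of lemmas there. We claim no novelty for the plan. We carry it out for general densities and direct it toward Theorem \ref{thm:ann}, with full proofs, and no result of \cite{OAI} is assumed. The exponential bounds come from the combination of Theorem \ref{thm:ann} with Section \ref{sec:frame}.

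\subsection*{Organization of remaining text}
Section \ref{sec:site} describes how the energy depends on one site. Section \ref{sec:frame} states the annulus estimate and derives the resolvent estimate from it. The three steps above are completed in the next sections: we build the cells in Section \ref{sec:cell}, compare energies in Section \ref{sec:comp}, and prove Theorem \ref{thm:ann} in Section \ref{sec:ann}. Appendix \ref{app:aux} records the results we quote, and Appendix \ref{app:loc} deduces Theorem \ref{thm:main} from the resolvent estimate.

\section{Single-site properties}\label{sec:site}
Fix $E\in\mathcal O$, and let $J$ be the adjacency operator. Conjugation by $(-1)^{x_1+x_2}$ turns $H-E$ into $J+V+4-E$. After translating $\rho$, we may therefore study $J+V$ at energy $0$, assuming $U\cap(-4,4)\neq\emptyset$.

Constants $C,c>0$ depend only on $\rho$ and $E$. For lattice points, $|x|$ is the maximum norm, $Q_r(z)=\{x:|x-z|\le r\}$, and $Q_r=Q_r(0)$. For other vectors $|\cdot|$ is Euclidean. We identify functions with multiplication operators, and write $\|\nabla f\|^2$ for the sum of $|f_x-f_y|^2$ over edges.

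\begin{defn}
Let $\Omega$ be a finite square or a discrete torus. An \emph{absorbing potential} is a function $\zeta:\Omega\to\C$ with $\Gamma:=-\im\zeta\ge0$. Its Green function and \emph{scattering matrix} are
\[
G=(J+\zeta)^{-1},\qquad S=1+2i\sqrt\Gamma\,G\sqrt\Gamma .
\]
For $f,f':\Omega\to\R^k$, let $\cQ(f,f')=\frac12\sum_{a,b}|S_{ab}|^2(f_a-f_b)\cdot(f'_a-f'_b)$. We call $\cQ(f):=\cQ(f,f)$ the \emph{energy} of $f$.
\end{defn}

In the random systems of Sections \ref{sec:cell}--\ref{sec:ann}, the values at sites with $\Gamma_x=0$ have a joint density. The determinant of $J+\zeta$, or of a principal submatrix, is a nonzero polynomial in these values. So the inverses we use exist almost surely, and we discard the exceptional sets.

The matrix $G$ is symmetric, and $\im G:=(G-G^*)/2i=G\Gamma G^*=G^*\Gamma G$. It follows that $S$ is symmetric and unitary, and that
\begin{equation}\label{eq:ward}
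\sum_y\Gamma_y|G(x,y)|^2=\im G(x,x),\qquad\|\sqrt\Gamma\,G\sqrt\Gamma\|\le1 .
\end{equation}

Fix a site $x$, and let $G^0$ be the Green function of $\Omega\setminus\{x\}$. Put $\psi=\delta_x-G^0J\delta_x$ and $w=\langle J\delta_x,G^0J\delta_x\rangle$. These do not depend on $\zeta_x$, and
\begin{equation}\label{eq:schur}
G=G^0+\frac{\psi\psi^{\top}}{\zeta_x-w},\qquad \im w=\sum_{y\ne x}\Gamma_y|\psi(y)|^2 .
\end{equation}
Write $G^x$ for the Green function with $\zeta_x$ replaced by $-i$, and define
\[
e=e_x(f)=\sum_{y\neq x}\Gamma_y|\psi(y)|^2|f_y-f_x|^2,\qquad
e^*=e^*_x(f)=\frac{e}{|w+i|^2}=\sum_{y\ne x}\Gamma_y|G^x(x,y)|^2|f_y-f_x|^2 .
\]
Let $\cQ_\xi$ be the value of $\cQ(f)$ when $\zeta_x=\xi$.

\begin{lemma}\label{lem:site}
There are $\cQ^0\in\R$, $\alpha\in\C$ and $\beta\ge0$, independent of $\xi$, with $|\alpha|\le4e$, $\beta\le4e\im w$, and
\begin{equation}\label{eq:form}
\cQ_\xi=\cQ^0+\re\frac{\alpha}{\xi-w}-\frac{\beta}{|\xi-w|^2}.
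\end{equation}
Consequently
\begin{equation}\label{eq:lip}
|\cQ_\xi-\cQ_{\xi'}|\le\frac{12\,e\,|\xi-\xi'|}{|\xi-w|\,|\xi'-w|}.
\end{equation}
\end{lemma}
\begin{proof}
We may assume $f_x=0$. By unitarity, $\cQ(f)=\sum_a|f_a|^2-\sum_{a,b\ne x}|S_{ab}|^2f_a\cdot f_b$. For $a,b\neq x$ we have $S_{ab}=S^0_{ab}+2i\varphi_a\varphi_b/(\xi-w)$, where $S^0$ is unitary and $\varphi=\sqrt\Gamma\psi$. Expanding the square gives \eqref{eq:form} with
\[
\alpha=-4i\sum_{a,b\ne x}\overline{S^0_{ab}}\,\varphi_a\varphi_b\,f_a\cdot f_b,\qquad \beta=4\Big|\sum_{a\ne x}|\varphi_a|^2f_a\Big|^2.
\]
The bounds on $\alpha,\beta$ follow from Cauchy--Schwarz. For \eqref{eq:lip}, use that $|\xi-w|$ and $|\xi'-w|$ are at least $\im w$.
\end{proof}

Let $c_0\in(0,1)$ be the constant of Lemma \ref{lem:back} below. Fix a smooth even function $\kappa:\R\to[0,1]$, supported in $[-c_0,c_0]$ and equal to $1$ near $0$. For $0<\sigma\le1$, let $\nu_\sigma$ be the probability measure with density proportional to $\kappa(t)\sigma/(t^2+\sigma^2)$.

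\begin{lemma}\label{lem:close}
Let $\im\xi\le-\sigma$ and $r=|\xi-w|$. Then
\begin{equation}\label{eq:close}
\int\cQ_{\xi+i\sigma+t}\,d\nu_\sigma(t)\le\cQ_\xi+\frac{C\sigma e}{r(1+r)} .
\end{equation}
If $\xi=v-i\sigma$ with $v\in[-4,4]$, the left side is also at least $\cQ_\xi-Ce^*/\sigma$.
\end{lemma}
\begin{proof}
If $\im w=0$, then $e=0$ and there is nothing to prove. Otherwise put $\omega=w-\xi-i\sigma$, so that $\im\omega>0$ and $|\omega+i\sigma|=r$. The function $\hat\kappa(\omega)=\int\kappa(t)(t-\omega)^{-1}dt$ and its derivative are bounded in the upper half plane. The normalizing constant $Z$ of $\nu_\sigma$ is at least $c$. Hence
\[
\left|\int\frac{d\nu_\sigma(t)}{t-\omega}-\frac1{\xi-w}\right|
=\frac{\sigma}{Zr}\left|\frac{\hat\kappa(\omega)-\hat\kappa(i\sigma)}{\omega-i\sigma}\right|\le\frac{C\sigma}{r(1+r)} .
\]
This controls the term of \eqref{eq:form} containing $\alpha$. By Jensen's inequality it also gives $\int|t-\omega|^{-2}d\nu_\sigma\ge r^{-2}(1-C\sigma/(1+r))$. Since $\beta\le4er$, we get \eqref{eq:close}.

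For the lower bound, use \eqref{eq:lip} if $r\ge10$. If $r<10$, then $e\le Ce^*$ and the term containing $\alpha$ changes by at most $Ce$. The density of $\nu_\sigma$ is at most $C/\sigma$, so $\beta\int|t-\omega|^{-2}d\nu_\sigma\le Ce/\sigma$.
\end{proof}

We also need to know that absorption screens, and that very weak absorption can be ignored.

\begin{lemma}\label{lem:pert}
\begin{enumerate}
\item Let $0<\gamma\le1$ and $\chi:\Omega\to\R$. Suppose $|\chi_x-\chi_y|\le\gamma/10$ on edges with $\Gamma_x,\Gamma_y\ge\gamma$, and $\chi_x=\chi_y$ on all other edges. Then $|S_{ab}|\le4e^{-|\chi_a-\chi_b|}$.
\item Suppose $\Gamma=\gamma$ on a set $X$, and let $G',S'$ be obtained by deleting the absorption on $X$. With $\beta=\gamma\sum_{x\in X}\im(G+G')(x,x)$, we have $\|S-S'\|_\HS^2\le8\beta+\beta^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix $e^{\pm\chi}(J+\zeta)e^{\mp\chi}$ has imaginary part at most $-\Gamma/2$. So $\|\sqrt\Gamma e^{\pm\chi}Ge^{\mp\chi}\sqrt\Gamma\|\le2$, which proves the first statement. For the second, row $x\in X$ of $S-S'$ has squared norm $4\gamma\im G(x,x)$, and so does column $x$. The remaining block is a block of $-2\gamma\sqrt\Gamma G\one_XG'\sqrt{\Gamma'}$, which we bound by \eqref{eq:ward}.
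\end{proof}

\section{General framework}\label{sec:frame}
In this section we reduce the following resolvent estimate to the annulus estimate. It implies Theorem \ref{thm:main} by standard arguments, given in Appendix \ref{app:loc}.

\begin{theorem}\label{thm:res}
Let $G_L$ be the inverse of the restriction of $J+V$ to $Q_L$. There are arbitrarily large $L$ such that $\E|G_L(0,y)|^{1/12}\le L^{-10}$ whenever $|y|=L$.
\end{theorem}

By lower semicontinuity we can write $\rho=p+\rho_*$, where $p\ge0$ is smooth and compactly supported in $U$, $\rho_*\ge c\rho$, and $\theta:=\int\rho_*\le10^{-8}$. When sampling $V_x$ we also record which of the two components was used. The site is \emph{marked} if it was $p$, and $\fM$ is the set of marked sites.

The variable $V_x+t\one_{\fM}(x)$ has density $\rho_t=\rho_*+p(\cdot-t)$. Since $\rho_*$ is bounded below near the support of $p$,
\begin{equation}\label{eq:shift}
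\int\frac{\rho_t^2}{\rho}\le1+Ct^2,\qquad\int\frac{\rho^2}{\rho_t}\le1+Ct^2,\qquad\text{for }|t|\le c .
\end{equation}

A \emph{cutoff across the ring} $\cR=\{r\le|x|\le r'\}$ is a function $\chi$ with values in $[0,1]$ and the following properties. It equals $0$ for $|x|<r$ and $1$ for $|x|>r'$. It changes by at most $2/(r'-r)$ along edges with both ends in $\fM\cap\cR$, and does not change along other edges.

\begin{lemma}\label{lem:path}
Let $\fM$ be any random set with $\PP[X\cap\fM=\emptyset]\le(2\theta)^{|X|}$ for all $X$. With probability at least $1-2e^{-k}$, every self-avoiding path of $k$ edges from a given site has at least $k/2$ edges inside $\fM$. A cutoff across $\cR$ exists with probability at least $1-Cr'^2e^{-(r'-r)}$.
\end{lemma}
\begin{proof}
A path violating the first statement has at least $k/4$ sites outside $\fM$, and $4^k2^{k+1}(2\theta)^{k/4}\le2e^{-k}$. For the second, let $d(x)$ be the least number of edges inside $\fM\cap\cR$ on a path from the origin to $x$, and take $\chi=\min\{1,2d/(r'-r)\}$.
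\end{proof}

\begin{defn}\label{def:ins}
For $R\in\Z_+$, let
\[
\cA=\{R\le|x|\le6R\},\quad\cR^-=\{R\le|x|\le2R\},\quad\cR^+=\{5R\le|x|\le6R\},\quad\Gamma^\pm=R^{-1}\one_{\fM\cap\cR^\pm}.
\]
We call $R$ \emph{$\varepsilon$-insulating} if there are a torus containing $Q_{7R}$, and a deterministic absorbing potential on the complement of $\cA$ in it, with the following property. Extend this potential by $V-i\Gamma^--i\Gamma^+$ on $\cA$, and call the resulting operator $\sK$. Then with probability at least $1-\varepsilon$, $\sK$ is invertible and
\[
\tau:=\sqrt{\Gamma^+}\,\sK^{-1}\sqrt{\Gamma^-}\qquad\text{satisfies}\qquad\|\tau\|_\HS\le\varepsilon .
\]
\end{defn}

\begin{theorem}[Annulus estimate]\label{thm:ann}
For each $\varepsilon>0$ there are arbitrarily large $R_0\in\Z_+$ such that every integer in $[R_0,R_0^2]$ is $\varepsilon$-insulating.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:res}]
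Let $\varepsilon$ be small; the constants below do not depend on it. Take a large $R_0$ from Theorem \ref{thm:ann}, let $L=10R_0^2$, and fix $y$ with $|y|=L$. Let $R_l=8^lR_0$, $0\le l<m$, be all scales of this form up to $R_0^2$. Then $m\ge c\log L$. We attach the index $l$ to the objects of Definition \ref{def:ins} at scale $R_l$.

Call $l$ \emph{good} if $\sK_l$ is invertible, $\|\tau_l\|_\HS\le\varepsilon$, and there are cutoffs $\chi_l^\pm$ across both rings $\cR_l^\pm$. The annuli $\cA_l$ are disjoint, so these events are independent. Each has probability at least $1-2\varepsilon$.

Let $t_l^\pm$ be uniform on $[-1,1]$, independent of each other and of $(V,\fM)$. On $Q_L$ put
\[
\sH=J+V+\sum_l(t_l^-\Gamma_l^-+t_l^+\Gamma_l^+).
\]
Let $\sH_l$ be the operator on $Q_L$ with the potential of $\sK_l$ on $Q_{3R_l}$ and that of $\sH$ elsewhere. It depends only on $t_l^+$ and on the shifts of index greater than $l$.

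For good $l$, the operator $\sH_l$ is almost surely invertible. Indeed, a null vector $u$ vanishes on $\fM\cap\cR_l^-$. So $\chi_l^-u$ is a null vector of $\sH$, and $(1-\chi_l^-)u$ is one of $\sK_l$.

\begin{cla}\label{cla:fact}
If $l$ is good, there are matrices $B_l^\pm$, affine in $t_l^\pm$ with coefficients of norm at most $C$ and independent of the other shifts, with the following property. If $\sM=\sH$, or $\sM=\sH_k$ for a good $k<l$, then
\[
\sM^{-1}(y,x)=\delta_y^\top\sH_l^{-1}\sqrt{\Gamma_l^+}\;B_l^+\tau_lB_l^-\sqrt{\Gamma_l^-}\,\sM^{-1}\delta_x,\qquad\forall\,|x|<R_l .
\]
\end{cla}
\begin{proof}
We drop the index $l$ except in $\sH_l$. By the definition of a cutoff, the equations
\begin{align*}
\sH_l\chi^--\chi^-\sM&=[J,\chi^-]-(t^-+i)\Gamma^-\chi^-=\sqrt{\Gamma^-}B^-\sqrt{\Gamma^-},\\
(1-\chi^+)\sK-\sH_l(1-\chi^+)&=[J,\chi^+]-(t^++i)\Gamma^+(1-\chi^+)=\sqrt{\Gamma^+}B^+\sqrt{\Gamma^+}
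\end{align*}
define matrices of the required kind. Multiplying the first by $\delta_y^\top\sH_l^{-1}$ and $\sM^{-1}\delta_x$ gives
\[
\sM^{-1}(y,x)=\delta_y^\top\sH_l^{-1}\sqrt{\Gamma^-}B^-\sqrt{\Gamma^-}\sM^{-1}\delta_x .
\]
Multiplying the second by $\delta_y^\top\sH_l^{-1}$ and $\sK^{-1}\sqrt{\Gamma^-}$ gives $\delta_y^\top\sH_l^{-1}\sqrt{\Gamma^-}=\delta_y^\top\sH_l^{-1}\sqrt{\Gamma^+}B^+\tau$.
\end{proof}

Let $l_1<\dots<l_k$ be the good indices. Define $Y_k=\tau_{l_k}$ and, for $j<k$,
\[
Y_j=Y_{j+1}B^-_{l_{j+1}}\sqrt{\Gamma^-_{l_{j+1}}}\,\sH_{l_j}^{-1}\sqrt{\Gamma^+_{l_j}}\,B^+_{l_j}\tau_{l_j}.
\]
Applying Claim \ref{cla:fact} $k$ times, we obtain
\begin{equation}\label{eq:chain}
|\sH^{-1}(y,0)|\le C\Big(1+\sum_{l\text{ good}}\big\|\sqrt{\Gamma_l^+}\sH_l^{-1}\delta_y\big\|\Big)\,\|Y_1\|_\HS\,\|\sH^{-1}\delta_0\|,
\end{equation}
where $\|Y_1\|_\HS$ is read as $1$ if $k=0$.

Neither $Y_{j+1}$ nor $\tau_{l_j}$ depends on the pair $(t^+_{l_j},t^-_{l_{j+1}})$. We average over this pair. Expand the two affine factors $B$, and apply Lemma \ref{lem:weak} with $\Gamma=\Gamma^+_{l_j}+\Gamma^-_{l_{j+1}}$ on each line parallel to the diagonal. This shows that the average of $\|Y_j\|_\HS^{1/2}$ is at most $C\sqrt\varepsilon\,\|Y_{j+1}\|_\HS^{1/2}$. Doing so for $j=1,2,\dots$ in turn, and then using the independence of the good events, we get
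\[
\E\|Y_1\|_\HS^{1/2}\le\E(C\sqrt\varepsilon)^k\le(C\sqrt\varepsilon+2\varepsilon)^m .
\]
By Lemma \ref{lem:apriori}, the other two factors in \eqref{eq:chain} have moments of order $\frac12$ at most $CL^2$. H\"older's inequality gives $\E|\sH^{-1}(y,0)|^{1/6}\le CL^2(C\sqrt\varepsilon)^{m/3}$.

It remains to remove the shifts. Each ring at scale $R_l$ has at most $CR_l^2$ sites, shifted by at most $1/R_l$. By \eqref{eq:shift} and Cauchy--Schwarz,
\[
\E|G_L(0,y)|^{1/12}\le C^m\big(\E|\sH^{-1}(y,0)|^{1/6}\big)^{1/2}\le CL\,(C\varepsilon^{1/12})^m .
\]
Since $m\ge c\log L$, this is at most $L^{-10}$ when $\varepsilon$ is small enough.
\end{proof}

\section{Resonant cells}\label{sec:cell}
\subsection{Construction}
A cell is a piece of a periodic insulator containing one bound state, cut along a level set of that state. Fix a compact interval $I\subset U\cap(-4,4)$ of positive length, with midpoint $v_*$. For $A\subset\Z^2$, let $A^\circ$ be the set of points of $A$ whose four neighbors lie in $A$.

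\begin{lemma}\label{lem:back}
There are $c_0,C_1>0$ such that the following holds for all large $N$, with $\delta=e^{-N}$. There exist $W:\Z^2\to I$ with values at distance at least $c_0$ from $\partial I$, a solution $\phi\in\ell^2(\Z^2)$ of $(J+W)\phi=0$ with $\phi(0)=1$, and a set $A\subset Q_{C_1N}$ with $0\in A^\circ$, such that:
\begin{enumerate}
\item the restriction of $J+W$ to $\Z^2\setminus\{0\}$ has an inverse $G_W$ with $\|G_W\|\le C$;
\item $|\phi|\le N^3\delta$ outside $A^\circ$;
\item $|\phi|\ge N^{-3}\delta$ at both ends of every edge joining $A$ to its complement.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: a periodic insulator.} We use sums of thin spectra, as in \cite{DFG}. Fix a small $\epsilon>0$. Sample $P$ independent uniform variables on $[-\epsilon,\epsilon]$, and extend them to a $P$-periodic potential $W_1$ on $\Z$. The spectrum $\Sigma$ of $J+W_1$ is a union of $P$ intervals.

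If $E'\in\Sigma$, there is a Bloch solution, whose modulus attains its maximum at some $x\in[1,P]$. Let $r=\lfloor P/3\rfloor$. The Green function of $[x-r,x+r]$ at $E'$, if defined, then has modulus at least $\frac12$ between $x$ and one endpoint. Lemma \ref{lem:1d} gives $\E|\Sigma|\le CPe^{-cP}$. So we can choose $P$ and $W_1$ with $|\Sigma+\Sigma|\le2P|\Sigma|<\epsilon$.

Hence $J+W_1(x_1)+W_1(x_2)+t$ is invertible on $\ell^2(\Z^2)$ for a nonempty open set of real $t$ within $\epsilon$ of $v_*$. Its Green function between two neighbors is analytic in $t$ on the connected set $\C\setminus(-\Sigma-\Sigma)$, and is asymptotic to $-t^{-2}$. We choose $t$ so that none of these entries vanishes. By periodicity they are bounded below.

\emph{Step 2: a bound state.} Replace the potential by $v_*$ on a large square $Q$, and call the operator $\sM$. Since $|v_*|<4$, there is a unit vector $\varphi$ with $\|\sM\varphi\|\le\epsilon$, such that $\varphi$ and $\sM\varphi$ are supported in $Q$. If $\sM$ is invertible, then $\one_Q\sM^{-1}\one_Q$ has an eigenvalue $\lambda$ with $|\lambda|\ge1/\epsilon$, and $\sM-\lambda^{-1}\one_Q$ has a kernel. In either case some finite modification of the periodic operator has a nonzero kernel. It is Fredholm, so the kernel is finite dimensional.

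Changing the potential slightly at a site where some null vector is nonzero lowers the dimension of the kernel by exactly one. So we may assume the kernel is spanned by one function $\phi$, and after a translation that $\phi(0)=1$. A null vector of the restriction to $\Z^2\setminus\{0\}$ is mapped by the full operator to a multiple of $\delta_0$. Pairing with $\phi$ shows that this multiple is zero, and then the vector is zero. Thus the restriction has a bounded inverse $G_W$.

By the Combes--Thomas bound, $|G_W(x,y)|\le Ce^{-c|x-y|}$. By the resolvent identity and Step 1, there is $r_0$ with $|G_W(x,y)|\ge c$ for all neighbors $x,y\notin Q_{r_0}$.

\emph{Step 3: a regular level set.} Add to the potential on $\Z^2\setminus\{0\}$ independent uniform noise of a small fixed width. Redefine $\phi=\delta_0-G_WJ\delta_0$ and $W_0=\langle J\delta_0,G_WJ\delta_0\rangle$. All the properties above persist.

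Let $x,y\notin Q_{r_0}$ be neighbors with $\phi(x)\neq0$. Increasing $W_x$ by $t$ changes the ratio $\varrho=\phi(y)/\phi(x)$ to $\varrho+t(\varrho\, G_W(x,x)-G_W(x,y))$. If $|\varrho|\le N^{-3}$, the slope has modulus at least $c$. Therefore $\PP[|\phi(y)|<N^{-3}|\phi(x)|]\le CN^{-3}$.

Choose $C_1$ so that $|\phi|<\delta$ outside $Q_{C_1N}$. By a union bound, we can fix the noise so that $|\phi|$ changes by a factor at most $N^3$ along every edge in $Q_{C_1N+1}\setminus Q_{r_0}$. The cone property (see \cite[Section 2]{LZ}) gives a point of $Q_{r_0+2}\setminus Q_{r_0}$ where $|\phi|\ge c$. Indeed, the equation at $x+(1,0)$ forces $|\phi|\ge c|\phi(x)|$ at one of $x+(1,0)$, $x+(2,0)$, $x+(1,\pm1)$, and we iterate this from the origin. So $|\phi|\ge N^{-C}>\delta$ on all of $Q_{r_0+2}\setminus Q_{r_0}$. Take $A=Q_{r_0}\cup\{|\phi|\ge\delta\}$.
\end{proof}

\begin{defn}
Let $M=\exp(\log^2N)$, $K=\exp(\log^9N)$ and $\sigma=M^4\delta^2$. The \emph{cell} $\cC$ of size $N$ consists of $A$ and its neighbors, and $\cC\setminus A^\circ$ is its \emph{rim}. We define two product laws $\po$ (\emph{open}) and $\pc$ (\emph{closed}) for the potential on $\cC$. Under both, $\zeta_x$ is uniform on $I$ on the rim, and uniform on $[W_x-\delta^3,W_x+\delta^3]$ on $A^\circ\setminus\{0\}$. Under $\po$ we set $\zeta_0=W_0-i\sigma$. Under $\pc$ we give $\zeta_0-W_0$ the law $\nu_\sigma$.
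\end{defn}

For $0\le\gamma\le1$, let $\mu_\gamma$ be the law of $V_x-i\gamma\one_\fM(x)$. We call the laws $\mu_\gamma$ and the uniform law on $I$ \emph{regular}. Under a regular law, given the imaginary part, the real part has density at most $C/(1+v^2)$. By \eqref{eq:schur}, averaging over a regular $\zeta_x$ alone gives
\begin{equation}\label{eq:weg}
\E\big[(1+|\zeta_x|^2)\im G(x,x)\big]\le C,\qquad\PP\big[|\zeta_x|+|G(x,x)|>\lambda\big]\le C/\lambda .
\end{equation}

\subsection{The center sees the rim}
\begin{lemma}\label{lem:vis}
Let $B=Q_{2C_1N}$ lie in a torus, and fix the absorbing potential outside $B$. Let $\zeta$ have law $\po$ on $\cC$ and independent regular laws on $B\setminus\cC$. For $b$ in the rim, let $\mathcal B_b$ be the event $\sigma|G^b(0,b)|^2\le K^{-2}$. Then for all $y\in B\setminus A^\circ$ with $y\ne b$,
\[
\PP[\mathcal B_b]\le N^C/M,\qquad\E\big[(1+|\zeta_y|^2)|G^b(b,y)|^2;\,\mathcal B_b\big]\le N^C/M .
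\]
\end{lemma}
\begin{proof}
We first prove that
\begin{equation}\label{eq:vis}
\PP\big[\sigma|G^b(0,b)|^2\le K^{-1}\big]\le N^C/M .
\end{equation}
Condition on $\zeta$ in $A^\circ\setminus\{0\}$, replace $W$ by $\zeta$ there, and redefine $\phi$ and $W_0$ as in Step 3 above. This changes them by $O(\delta^3)$. So Lemma \ref{lem:back} still holds up to constant factors, and $|\zeta_0-W_0|\le2\sigma$.

Let $B'=Q_{\log^3N}(b)\setminus A^\circ$. For now, replace the potential on $B'$ by $W-iM^{-10}$, and put $\psi=G\delta_0$. By \eqref{eq:weg}, with probability at least $1-N^C/M$ we have $|\zeta_x|+|G(x,x)|\le M$ on $B\setminus(A^\circ\cup B')$. On this event \eqref{eq:ward} gives $\sigma|\psi|^2\le M$ on that set, and $\sigma|\psi|^2\le M^{10}$ on $B'$.

Let $g$ be the restriction of $(J+W)(\psi\one_{B^\circ})$ to $\Z^2\setminus\{0\}$. It is supported in $B\setminus A^\circ$. We have $\sqrt\sigma|g|\le CM^{3/2}$ everywhere, and $\sqrt\sigma|g|\le M^{-5}$ on $B'$. Moreover
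\[
\psi\one_{B^\circ}=\psi(0)\phi+G_Wg,\qquad1=(\zeta_0-W_0)\psi(0)-\sum_x\phi(x)g(x),
\]
where the second identity is the equation for $\psi$ at $0$. The last sum is at most $N^C\delta M^{3/2}/\sqrt\sigma\le\frac12$ in modulus, so $|\psi(0)|\ge1/(4\sigma)$. The first identity and the decay of $G_W$ now give
\[
\sqrt\sigma\,|G(0,b)|\ge cN^{-3}M^{-2}-N^C\big(M^{-5}+e^{-c\log^3N}M^{3/2}\big)\ge M^{-3}.
\]

Next set $\zeta_b=-i$, which costs a factor at most $M^{11}$ by \eqref{eq:schur}. Then restore the other values on $B'$ one at a time. As a function of the value $\xi$ being restored, $G^b(0,b)=(\alpha+\beta\xi)/(\xi-w)$, and the present value $\xi_0$ has $|\xi_0-w|\ge M^{-10}$. With probability at least $1-C/M$, the true value is within $M$ of $\xi_0$ and at distance at least $2/M$ from any zero of the numerator. In that case the step costs a factor at most $M^{14}$. There are at most $C\log^6N$ steps, and \eqref{eq:vis} follows.

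For the second estimate, condition on everything except $v=\re\zeta_y$. We have $|G^b(b,y)|^2\le\im G^b(y,y)=\im\omega/|v-\omega|^2$ for some $\omega$, and may assume $\im\omega>0$. So the weighted law of $v$ is at most $C$ times the Cauchy law with parameter $\omega$. Under that law $G^b(0,b)=\alpha'+\beta'/(v-\omega)$ is uniformly distributed on a circle. Its modulus is below $K^{-1/2}$ times its supremum with probability at most $CK^{-1/2}$. Finally, the event $\sup_v\sigma|G^b(0,b)|^2\le K^{-1}$ is contained in the event in \eqref{eq:vis}.
\end{proof}

\section{Comparison of energies}\label{sec:comp}
\subsection{Potentials with open cells}
Let $N_n=10^n$ and $s_n=\exp(-N_n^4)$. Throughout, $n\ge n_0$ with $n_0$ a large constant, and $N=N_n$. We work on a torus $\T$ of side $\ell\ge N_{n+1}^3$.

\begin{defn}
A \emph{profile} of level $n$ consists of functions $s:\T\to[0,s_n]$, $s^+:\T\to[0,s_{n+1}]$ and $\gamma:\T\to(0,1]$, such that $\omega:=s+s^+$ satisfies $\omega_z\le2\omega_{z'}$ whenever $|z-z'|\le N^2$.
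\end{defn}

Let $\alpha$ index the translates $\cC_\alpha$ of the cells of sizes $N$ and $10N$. For a cell centered at $z$, put $s_\alpha=s_z$ or $s_\alpha=s_z^+$ respectively. Write $\mu^B=\bigotimes_{x\in B}\mu_{\gamma_x}$. For $D\subset\T$, define a signed measure of total mass one on potentials outside $D$ by
\begin{equation}\label{eq:law}
\PP^D=\sum_{\Pi}\ \bigotimes_{\alpha\in\Pi}s_\alpha(\po_\alpha-\pc_\alpha)\ \otimes\ \mu^{\T\setminus(D\cup\bigcup_{\alpha\in\Pi}\cC_\alpha)} .
\end{equation}
The sum is over families of disjoint cells avoiding $D$. We write $\PP=\PP^\emptyset$, and $\E^D,\E$ for expectations. In words, a closed cell occurring in the potential is opened, and $s_\alpha$ is the overall probability that this happens at $\alpha$. Let $\epsilon_x=\max\{s_\alpha^{1/2}:x\in\cC_\alpha\}$.

\begin{lemma}\label{lem:law}
Each $\PP^D$ is a probability measure. For $x\notin D$,
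\begin{equation}\label{eq:rec}
(1-\epsilon_x)\,\PP^{D\cup\{x\}}\otimes\mu^{\{x\}}\le\PP^D-\sum_{\alpha}s_\alpha\,\PP^{D\cup\cC_\alpha}\otimes\po_\alpha\le\PP^{D\cup\{x\}}\otimes\mu^{\{x\}},
\end{equation}
where $\alpha$ runs over the cells that contain $x$ and avoid $D$. In particular, for $B$ disjoint from $D$,
\begin{equation}\label{eq:dom}
\PP^D\ge\Big(1-\sum_{x\in B}\epsilon_x\Big)\,\PP^{D\cup B}\otimes\mu^B .
\end{equation}
Under $\PP$, the set $\fM:=\{x:\Gamma_x\ge\gamma_x\}$ satisfies the hypothesis of Lemma \ref{lem:path}.
\end{lemma}
\begin{proof}
We use induction on $|\T\setminus D|$, as in the Lov\'asz local lemma. By \eqref{eq:law}, the middle expression in \eqref{eq:rec} equals the right one minus $\sum_\alpha s_\alpha\PP^{D\cup\cC_\alpha}\otimes\pc_\alpha$. Since $\rho_*\ge c$ on $I$, we have $\pc_\alpha\le e^{CN^3}\mu^{\cC_\alpha}$. The induction hypothesis gives $0\le\PP^{D\cup\cC_\alpha}\otimes\mu^{\cC_\alpha}\le2\,\PP^{D\cup\{x\}}\otimes\mu^{\{x\}}$. As $2e^{CN^3}\sum_\alpha s_\alpha\le\epsilon_x$, we obtain \eqref{eq:rec}, and with it positivity and \eqref{eq:dom}.

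Applying the upper bound in \eqref{eq:rec} at a site of $X$, a second induction gives
\[
\PP^D[X\cap\fM=\emptyset]\le\theta(2\theta)^{|X|-1}+\sum_\alpha s_\alpha(2\theta)^{|X|-|\cC_\alpha|}\le(2\theta)^{|X|}.\qedhere
\]
\end{proof}

\subsection{Open cells control the local energy}
Fix $F:\T\to\R^k$, and define
\[
\se(x)=\E\,e_x^*(F),\qquad o_z=\max_{|y-z|\le N^2}|F_y-F_z|^2,\qquad\be(z)=o_z+\sum_{|x-z|\le N^2}\se(x).
\]
All errors in the next subsection will be bounded in terms of $\be$. The following estimate converts them into relative errors.

\begin{prop}\label{prop:obs}
For every profile, $\sum_z\omega_z\be(z)\le e^{N/10}\big(\E\cQ(F)+\|\nabla F\|^2\big)$.
\end{prop}

Fix $z$, and consider the vector-valued function
\[
u(x)=\big(\sqrt{\Gamma_y}\,|F_y-F_z|\,G(x,y)\big)_{|y-z|>N^2}.
\]
It solves $(J+\zeta)u=0$ in $Q_{N^2}(z)$, and its source does not depend on the potential there. Write $u^x$ or $u^B$ when the potential is replaced by $-i$ at $x$ or on $B$, and put $\mathcal E_B=\sum_{x\in B}|u^B(x)|^2$. For $x\in Q_{N^2}(z)$, \eqref{eq:ward} gives
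\begin{equation}\label{eq:base}
e^*_x(F)\le2|u^x(x)|^2+4o_z,\qquad|u^x(x)|^2\le2e_x^*(F)+2o_z .
\end{equation}

\begin{lemma}\label{lem:loc}
Let $B\subset Q_{N^2}(z)$ contain a possibly empty set $A$ and all its neighbors. For every absorbing potential and every $x\in B$,
\begin{equation}\label{eq:pt}
|u(x)|^2\le C\mathcal E_B\Big(\one_{x\notin A}+\sum_{y\in B\setminus A^\circ}(1+|\zeta_y|^2)|G(x,y)|^2\Big).
\end{equation}
If $\widetilde\E$ averages over independent regular values on $B\setminus A^\circ$, all other values being fixed, then
\begin{equation}\label{eq:two}
\widetilde\E|u^x(x)|^2\le N^C\mathcal E_B,\qquad\mathcal E_B\le N^C\sum_{y\in B\setminus A^\circ}\widetilde\E|u^y(y)|^2 .
\end{equation}
In addition,
\begin{equation}\label{eq:env}
\E^B\mathcal E_B\le N^C\be(z).
\end{equation}
\end{lemma}
\begin{proof}
If $\zeta$ and $\zeta'$ agree outside $B$, their solutions satisfy
\[
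u'=\one_{A^c}u-G'g,\qquad g=[J,\one_{A^c}]u+(\zeta'-\zeta)\one_{A^c}u .
\]
Here $g$ is supported in $B\setminus A^\circ$ and involves $u$ only on that set. Taking $u^B$ as the unprimed solution gives \eqref{eq:pt}. Apply it with $\zeta_x=-i$, when $|G^x(x,y)|^2\le\im G^x(y,y)$. With \eqref{eq:weg}, this yields the first bound in \eqref{eq:two}.

Now take $u^B$ as the primed solution. Then $\|\one_BG'\one_B\|\le1$, so $\mathcal E_B\le C\sum_{y\in B\setminus A^\circ}(1+|\zeta_y|^2)|u(y)|^2$. Also $u(y)=(1-(\zeta_y+i)G(y,y))u^y(y)$. By \eqref{eq:weg}, all these $\zeta_y$ and $G(y,y)$ have modulus at most $N^C$ with probability at least $\frac12$. Since $\mathcal E_B$ does not depend on the values in $B$, the second bound follows. Finally, \eqref{eq:env} follows from the second bound with $A=\emptyset$, together with \eqref{eq:dom} and \eqref{eq:base}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obs}]
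Let $\alpha$ be either of the two cells centered at $z$. Let $\cC,A,B,\sigma,M,K$ be the corresponding objects of Section \ref{sec:cell}, translated to $z$. Write $\E_\alpha$ for expectation under $\PP^B\otimes\mu^{B\setminus\cC}\otimes\po_\alpha$.

Apply the upper bound in \eqref{eq:rec} to the sites of $B$ in turn, starting with $z$. It bounds $\PP$ by $\PP^B\otimes\mu^B$ plus at most $N^C$ terms of the form $s_{\alpha'}\PP^{D\cup\cC_{\alpha'}}\otimes\mu^D\otimes\po_{\alpha'}$, where $z\in D\cup\cC_{\alpha'}\subset Q_{N^2}(z)$. By \eqref{eq:two} and \eqref{eq:env}, these terms contribute at most $s_nN^C\be(z)$ to $\E|u^z(z)|^2$.

For the main term we apply \eqref{eq:two} twice to the set $\cC$: the first bound under $\mu^\cC$, and the second under $\po_\alpha$. This gives
\begin{equation}\label{eq:o1}
\se(z)\le4o_z+s_nN^C\be(z)+N^C\sum_{b\in\cC\setminus A^\circ}\E_\alpha|u^b(b)|^2 .
\end{equation}

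Fix $b$ in the rim. By \eqref{eq:pt} for the set $B$, Lemma \ref{lem:vis} and \eqref{eq:env},
\begin{equation}\label{eq:o2}
\E_\alpha\big[|u^b(b)|^2;\mathcal B_b\big]\le N^CM^{-1}\be(z).
\end{equation}
On the other hand, as a function of $v=\zeta_b\in I$,
\[
u(z)=u^b(z)-\vartheta(v)\,G^b(z,b)\,u^b(b),\qquad\vartheta(v)=\frac{v+i}{1+(v+i)G^b(b,b)} .
\]
Since $|G^b(b,b)|\le1$, we have $|\vartheta(v)-\vartheta(v')|\ge c|v-v'|$. So the average of $|u(z)|^2$ over $v$ is at least $c|G^b(z,b)|^2|u^b(b)|^2$. Hence
\begin{equation}\label{eq:o3}
\E_\alpha\big[|u^b(b)|^2;\mathcal B_b^c\big]\le CK^2\,\E_\alpha\big[\sigma|u(z)|^2\big].
\end{equation}
For large $N$, \eqref{eq:o1}--\eqref{eq:o3} combine to
\[
\se(z)\le4o_z+N^{-10}\be(z)+e^{N/20}\,\E_\alpha\big[\Gamma_z|u(z)|^2\big].
\]

Multiply by $s_\alpha$ and sum over the two cells centered at $z$. By \eqref{eq:rec} and \eqref{eq:dom},
\[
\sum_\alpha s_\alpha\E_\alpha\big[\Gamma_z|u(z)|^2\big]\le2\,\E\big[\Gamma_z|u(z)|^2\big]\le\tfrac12\,\E\sum_y|S_{zy}|^2|F_y-F_z|^2 .
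\]
The right side sums over $z$ to $\E\cQ(F)$. We also have $\sum_zo_z\le N^C\|\nabla F\|^2$ and, because $\omega$ varies slowly, $\sum_z\omega_z\be(z)\le\sum_zo_z+CN^4\sum_z\omega_z\se(z)$. All these sums are finite. So the term with $N^{-10}$ can be absorbed, and the proposition follows.
\end{proof}

\subsection{Almost monotonicity}
We say that $q$ is an \emph{$F$-functional} if $q=\min_{f\in\mathcal F}(\cQ(f)+c_f)$, where the $c_f$ are constants and $\mathcal F$ is a finite family of functions satisfying $|f_a-f_b|\le2|F_a-F_b|$ for all $a,b$.

\begin{lemma}\label{lem:der}
Let $q$ be an $F$-functional. For every profile,
\[
\partial_{s_z}\E q\ge-e^{-3N/2}\,\be(z),\qquad\partial_{s^+_z}\E\cQ(F)\le e^{30N}\,\be(z).
\]
Lowering $\gamma_x$ by $h\le\gamma_x/2$ raises $\E q$ by at most $Ch\log(2/\gamma_x)\,\se(x)$.
\end{lemma}
\begin{proof}
The bounds \eqref{eq:lip} and \eqref{eq:close} hold for $q$, with $e=4e_x(F)$. For \eqref{eq:close}, use the function $f$ that is optimal at $\xi$.

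By \eqref{eq:law}, $\partial_{s_\alpha}\PP=\PP^{\cC_\alpha}\otimes(\po_\alpha-\pc_\alpha)$. Let $\alpha$ have size $N$ and center $z$. By \eqref{eq:close}, $-\partial_{s_z}\E q$ is at most $C\sigma$ times the expectation of $e_z(F)/(r(1+r))$ under $\PP^{\cC_\alpha}\otimes\po_\alpha$, where $r=|W_0-i\sigma-w|$. Let $\lambda$ run over the $O(N)$ dyadic numbers in $[\sigma/2,1]$, and let $u_\lambda$ be the solution with $\zeta_z=W_0-i\lambda$. By considering the largest $\lambda\le\min\{r,1\}$, we see that
\[
\frac{e_z(F)}{r(1+r)}\le C\sum_\lambda\frac{\lambda\,e_z(F)}{|W_0-i\lambda-w|^2}\le C\sum_\lambda\big(\lambda|u_\lambda(z)|^2+o_z\big).
\]
In the system defining $u_\lambda$ we have $\lambda|G(z,y)|^2\le\im G(y,y)$. Apply \eqref{eq:pt} to the set $\cC_\alpha$, noting that $z\in A$. With \eqref{eq:weg} and \eqref{eq:env}, this bounds the expectation by $N^C\be(z)$. Since $\sigma=M^4e^{-2N}$, the first inequality follows. The second follows from the last statement of Lemma \ref{lem:close}, together with \eqref{eq:base}, \eqref{eq:two} and \eqref{eq:env}.

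The only part of $\PP$ that depends on $\gamma=\gamma_x$ is $\PP^{\{x\}}\otimes\mu_\gamma$. Fix the potential off $x$, and regard $q$ as a function of $\zeta_x$. Integrating \eqref{eq:close} with $\sigma=h$ gives
\[
\int(p*\nu_h)(v)\,q(v-i\gamma+ih)\,dv\le\int p(v)\,q(v-i\gamma)\,dv+Ch\log(2/\gamma)\,e_x^*(F).
\]
Since $\nu_h$ is even and has variance $O(h)$, the function $p*\nu_h-p$ is $O(h)$. It has integral zero and support in a fixed compact set. So by \eqref{eq:lip} with $\xi'=-i$, replacing $p*\nu_h$ by $p$ costs another $Ch\log(2/\gamma)e_x^*(F)$. Finally, $\E^{\{x\}}e_x^*(F)\le2\se(x)$ by \eqref{eq:dom}.
\end{proof}

Call a profile \emph{simple} if $s^+=0$, $s\ge s_{n+1}^{1/2}$ and $s_{n+1}^2\le\gamma\le s_n^2$. For simple profiles, write $(s,\gamma)\succ(\tilde s,\tilde\gamma)$ if $\tilde s\le s$, $\tilde\gamma\le\gamma$, and $s_x=s_n$ wherever $\tilde\gamma_x<\gamma_x$. We call the constant profiles $(s_n,s_n^2)$ and $(s_{n+1}^{1/2},s_{n+1}^2)$ the \emph{top} and the \emph{bottom} of level $n$.

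\begin{prop}\label{prop:comp}
If $(s,\gamma)\succ(\tilde s,\tilde\gamma)$, then for every $F$ and every $F$-functional $q$,
\[
\E_{\tilde s,\tilde\gamma}\,q\le\E_{s,\gamma}\,q+e^{-N}\big(\E_{s,\gamma}\cQ(F)+\|\nabla F\|^2\big).
\]
\end{prop}
\begin{proof}
First move $\gamma$ linearly to $\tilde\gamma$, and then move $\log s$ linearly to $\log\tilde s$, each in unit time. We stay within the set of profiles. By Lemma \ref{lem:der} and Proposition \ref{prop:obs}, $\E q$ increases at a rate at most
\[
CN^4\big(s_n+e^{-3N/2}\big)\sum_z\omega_z\be(z)\le e^{-1.3N}\big(\E\cQ(F)+\|\nabla F\|^2\big).
\]
Taking $q=\cQ(F)$, Gronwall's inequality shows that the last bracket at most doubles along the path. Now integrate.
\end{proof}

From now on, unless another choice is stated, $F$ is the embedding
\[
F(x)=\tfrac{\ell}{2\pi}\big(e^{2\pi ix_1/\ell},\,e^{2\pi ix_2/\ell}\big)\in\C^2=\R^4 .
\]
Thus $c|a-b|\le|F_a-F_b|\le C|a-b|$ and $\|\nabla F\|^2\le2\ell^2$. Let $\cD_n$ and $\cD_n'$ be the values of $\ell^{-2}\E\cQ(F)$ at the top and the bottom of level $n$.

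\begin{prop}\label{prop:bdd}
Uniformly in $n$ and $\ell$, we have $\cD_n\le C$ and $\cD_{n+1}\le\cD_n'+Ce^{-N_n}$. For every simple profile and every function $f$,
\begin{equation}\label{eq:dir}
\E\cQ(f)\le C\|\nabla f\|^2 .
\end{equation}
\end{prop}
\begin{proof}
Begin at level $n_0$ with $s=s_{n_0}$, $s^+=0$ and $\gamma=1$. Let $d(a,b)$ be the least number of edges inside $\fM$ on a path from $a$ to $b$. Lemma \ref{lem:pert} gives $|S_{ab}|\le4e^{-d(a,b)/10}$. So $\E|S_{ab}|^2\le Ce^{-c|a-b|}$ by Lemma \ref{lem:path}, and $\E\cQ(F)\le C\ell^2$. Now lower $\gamma$ to $s_{n_0}^2$. By Lemma \ref{lem:der} and Proposition \ref{prop:obs}, $\E\cQ(F)+2\ell^2$ grows by a factor depending only on $n_0$. Hence $\cD_{n_0}\le C$.

Proposition \ref{prop:comp} gives $\cD_n'+2\le(1+e^{-N})(\cD_n+2)$. From the bottom of level $n$, raise $s^+$ from $0$ to $s_{n+1}$ and then lower $s$ to $0$, keeping both constant in space. We arrive at the law of the top of level $n+1$. By the same two results, $\log(\ell^{-2}\E\cQ(F)+2)$ increases by at most
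\[
s_{n+1}^{1/2}e^{31N}+e^{-1.4N}\int_0^1\frac{ds}{s+s_{n+1}}\le e^{-N}.
\]
These errors are summable in $n$, which proves the first two statements.

At the top of level $n$, $\E|S_{x,x+y}|^2$ depends only on $y$. Since $\sum_x|f_{x+y}-f_x|^2\le C|y|^2\|\nabla f\|^2$, we get $\E\cQ(f)\le C\cD_n\|\nabla f\|^2$ there. Proposition \ref{prop:comp}, with $f$ in place of $F$, extends this to all simple profiles.
\end{proof}

\section{Capacity and analyticity: proof of the annulus estimate}\label{sec:ann}
\begin{proof}[Proof of Theorem \ref{thm:ann}]
Fix a large integer $\Lambda$; constants $C,c$ do not depend on it. We let $m\to\infty$, and $o(\cdot)$ refers to this limit with $\Lambda$ fixed.

Take $\ell=\lceil s_{2m}^{-100}\rceil$. By Proposition \ref{prop:bdd}, some $n\in[m,2m)$ has $\cD_n-\cD_{n+1}\le C/m$, and hence
\begin{equation}\label{eq:stall}
\cD_n'\ge\cD_n-o(1).
\end{equation}
Let $R_0=\lceil s_n^{-10}\rceil$, and let $R\in[R_0,R_0^2]$ be an integer. All estimates below are uniform in $R$. The bottom values $s'=s_{n+1}^{1/2}$ and $\gamma'=s_{n+1}^2$ are at most $R^{-200}$. Also $\log\ell\le CN^8$ and $\Lambda/R\le s_n^2$.

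Choose at least $c\ell^2/(\Lambda^2R)^2$ points $z_j\in\T$ at mutual distances at least $10\Lambda^2R$. \emph{Profile I} is the following simple profile. Put $\gamma=1/R$ on the rings $z_j+\cR^\pm$, and $\gamma=s_n^2$ outside $\bigcup_jQ_{2\Lambda^2R}(z_j)$. Let $X$ be the set where $\gamma$ has now been defined. Put $\gamma=\gamma'$ off $X$, and
\[
s_x=\max\big\{s',\ s_n2^{-\dist(x,X)/N^2}\big\}.
\]
Then $s=s'$ at distance more than $N^7$ from $X$, and $\text{top}\succ\text{I}\succ\text{bottom}$.

Let $\phi_j$ be the product of $F-F(z_j)$ with a $1/R$-Lipschitz function that equals $1$ on $Q_{7R}(z_j)$ and $0$ outside $Q_{8R}(z_j)$. We first show that $F$ is almost harmonic.

\begin{cla}\label{cla:harm}
There is $j$ with $\E_{\mathrm I}|\cQ(F,\phi_j)|=o(R^2)$.
\end{cla}
\begin{proof}
For a small $\lambda>0$, let $q$ be the minimum of $\cQ(F+\phi)$ over all choices of signs in $\phi=\lambda\sum_j\pm\phi_j$. Each such $\phi$ is $C\lambda$-Lipschitz. So $q$ is an $F$-functional, and
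\[
q\le(1+C\lambda^2)\cQ(F)-2\lambda\sum_j|\cQ(F,\phi_j)| .
\]
Each $\phi$ is also bounded by $CR$, so $\cQ(\phi)\le CR^2\sum_a\min\{1,4\Gamma_a\im G(a,a)\}$. At the bottom profile, \eqref{eq:rec} and \eqref{eq:weg} bound the expectation of this sum by $CR^2\ell^2(\gamma'+N^Cs')=o(\ell^2)$. By Cauchy--Schwarz, $\E q\ge(\cD_n'-o(1))\ell^2$ there.

By Proposition \ref{prop:comp}, the same lower bound holds for $\E_{\mathrm I}q$, while $\E_{\mathrm I}\cQ(F)\le(\cD_n+o(1))\ell^2$. With \eqref{eq:stall}, this gives
\[
2\lambda\sum_j\E_{\mathrm I}|\cQ(F,\phi_j)|\le(C\lambda^2+o(1))\ell^2.
\]
Let $\lambda\to0$ slowly.
\end{proof}

Fix this $j$. After translating the torus and subtracting a constant from $F$, we may assume $z_j=0$ and $F(0)=0$. Put
\[
Z_1=Q_{7R},\qquad Y=Q_{\Lambda^2R}\setminus Z_1,\qquad Z_2=\{\Lambda R\le|x|\le2\Lambda R\}\subset Y,\qquad Z_3=\T\setminus Q_{\Lambda^2R}.
\]
\emph{Profile II} is profile I with $\gamma$ raised to $\Lambda/R$ on $Z_2$. Let $f_*$ be a $1/R$-Lipschitz function with values in $[0,1]$, equal to $1$ for $|x|\le2R$ and to $0$ for $|x|\ge5R$.

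\begin{cla}\label{cla:small}
$\E_{\mathrm{II}}\min\{\cQ(f_*),1\}\le C/\log\Lambda+o(1)$.
\end{cla}
\begin{proof}
\emph{An analytic family.} The measure $\PP^Y$ is the same for profiles I and II. Sample the potential off $Y$ from it, and independently sample $V$ with its marks on $Y$. For $\im t\le0$, complete the potential by
\[
\zeta^t=V+t\,\frac\Lambda R\,\one_{\fM\cap Z_2}\quad\text{on }Y .
\]
We have $\sum_{x\in Y}\epsilon_x=o(1)$. By \eqref{eq:dom}, Lemma \ref{lem:pert} and \eqref{eq:weg}, profile I can be coupled with $\zeta^0$, and profile II with $\zeta^{-i}$, so that with probability $1-o(1)$ the scattering matrices differ by at most $R^{-50}$ in Hilbert--Schmidt norm.

Let $S_t$ be the compression to $Z_1\cup Z_3$ of the scattering matrix of $\zeta^t$. It is symmetric and rational in $t$. It is a contraction for $\im t\le0$, and unitary for real $t$. Put $S_\circ=S_{-i}$. Let $T$ be the block of the scattering matrix of $\zeta^{-i}$ with rows in $Z_2$ and columns in $Z_1\cup Z_3$, and let $g=\|T\|_\HS^2$. If $\varpi$ is the standard Cauchy law, then $\int S_t\,d\varpi=S_\circ$. Therefore
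\begin{equation}\label{eq:par}
1-S_\circ^*S_\circ=T^*T,\qquad\int\|S_t-S_\circ\|_\HS^2\,d\varpi(t)=g .
\end{equation}

There is a function $f$, equal to $1$ on $Z_2$ and to $0$ off $Y$, with $\|\nabla f\|^2\le C/\log\Lambda$: interpolate linearly in $\log|x|$. Since $g\le\cQ(f)$, \eqref{eq:dir} gives
\begin{equation}\label{eq:g}
\E\min\{g,1\}\le C/\log\Lambda+o(1),
\end{equation}
and also shows that $g$ is bounded in probability.

With probability $1-o(1)$ there is a cutoff $\chi$ across $Z_2$, and we work on this event. At $t=-i$ we have $G(b,a)=(G[J,\chi]G)(b,a)$ for $a\in Z_1$ and $b\in Z_3$. The commutator has norm at most $C/(\Lambda R)$ and is supported where $\Gamma=\Lambda/R$. Hence
\begin{equation}\label{eq:opaque}
\|\one_{Z_1}S_\circ\one_{Z_3}\|_\HS\le C\Lambda^{-2}g .
\end{equation}

Let $\Phi=F\one_{Z_1}$ and $\tilde F=F\one_{Q_{4\Lambda^2R}}$. Define
\[
h(t)=\tr\big(\Phi\cdot[\tilde F,S_t]\,\adj S_t\big),
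\]
where $\adj$ is the adjugate, and the dot denotes a sum over the four components. This is a bounded analytic function in the lower half plane. Put $\mathcal N_t=\frac12\sum_{a,b\in Z_1}|(S_t)_{ab}|^2|F_a-F_b|^2$. By the symmetry of $S_t$,
\begin{equation}\label{eq:trace}
\tr\big(\Phi\cdot[\tilde F,S_t]S_t^*\big)=\sum_{a\in Z_1}\sum_b|(S_t)_{ab}|^2F_a\cdot(F_a-\tilde F_b)=\mathcal N_t+O\big(\Lambda^2R^2\|\one_{Z_1}S_t\one_{Z_3}\|_\HS^2\big).
\end{equation}

\emph{Boundary values.} For real $t$ we have $\adj S_t=(\det S_t)S_t^*$. So $|h(t)|$ equals $|\cQ(\tilde F,\phi_j)|$ for the potential $\zeta^t$.

With probability $1-o(1)$ there is a cutoff across $\{3\Lambda^2R\le|x|\le4\Lambda^2R\}$, where $\gamma=s_n^2$. Lemma \ref{lem:pert} then bounds all scattering amplitudes across that ring by $4\exp(-cs_n^2R)\le\ell^{-10}$. So we may replace $F$ by $\tilde F$ in Claim \ref{cla:harm}, and $h(0)/R^2\to0$ in probability.

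For fixed real $t$, \eqref{eq:shift} shows that the law of $\zeta^t$ has a density with respect to that of $\zeta^0$, with second moment at most $\exp(Ct^2\Lambda^4)$. Thus $h(t)/R^2\to0$ in probability for each real $t$. By Fubini, $\varpi\{|h|>\eta R^2\}\to0$ in probability for each $\eta>0$.

By \eqref{eq:par}, \eqref{eq:opaque} and \eqref{eq:trace},
\[
\int|h|\,d\varpi\le2\mathcal N_{-i}+C\Lambda^2R^2(g+g^2).
\]
Here $\mathcal N_{-i}\le\cQ(\phi_j)$ and $\|\nabla\phi_j\|^2\le CR^2$. So $R^{-2}\int|h|\,d\varpi$ is bounded in probability, by \eqref{eq:dir}. Since $|h|^{1/2}$ is subharmonic,
\[
|h(-i)|^{1/2}\le\int|h|^{1/2}d\varpi\le\eta^{1/2}R+\Big(\varpi\{|h|>\eta R^2\}\int|h|\,d\varpi\Big)^{1/2}.
\]
We conclude that $h(-i)/R^2\to0$ in probability.

\emph{The interior value.} Suppose $g\le\frac12$. By \eqref{eq:par}, $|\det S_\circ|^2\ge1-g$, and $S_\circ^{-1}-S_\circ^*$ has trace norm at most $2g$. By \eqref{eq:opaque}, $\|\Phi\cdot[\tilde F,S_\circ]\|\le CR^2$. Hence \eqref{eq:trace} gives
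\[
\frac{h(-i)}{\det S_\circ}=\mathcal N_{-i}+O(gR^2),\qquad\text{so}\qquad\mathcal N_{-i}\le2|h(-i)|+CgR^2 .
\]
For the potential $\zeta^{-i}$ we therefore have
\[
\cQ(f_*)\le CR^{-2}\mathcal N_{-i}+g+\|\one_{Z_1}S_\circ\one_{Z_3}\|_\HS^2\le Cg+CR^{-2}|h(-i)| .
\]
Together with \eqref{eq:g}, this proves the claim.
\end{proof}

It remains to close the cells in the annulus $\cA$ around the origin. Let \emph{profile III} be profile II with the two rings $\cR^\pm$ around the origin omitted from $X$ in the formula for $s$. Then $\mathrm{II}\succ\mathrm{III}$. The quantity $\min\{\cQ(f_*),1\}$ is an $f_*$-functional, and $\|\nabla f_*\|^2\le C$. By Proposition \ref{prop:comp} and \eqref{eq:dir}, Claim \ref{cla:small} also holds for profile III.

For this profile $\sum_{x\in\cA}\epsilon_x=o(1)$. So by \eqref{eq:dom} we may replace its law by $\PP^\cA\otimes\mu^\cA$. By Lemma \ref{lem:pert} we may also delete the absorption $\gamma'$ between the two rings. Each change costs $o(1)$. The potential on $\cA$ is now $V-i\Gamma^--i\Gamma^+$, independent of the rest, and $\cQ(f_*)\ge4\|\tau\|_\HS^2$. Thus
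\[
\E\min\{\|\tau\|_\HS^2,1\}\le C/\log\Lambda+o(1).
\]
Given $\varepsilon\in(0,1)$, choose $\Lambda$ and then $m$ so large that the right side is less than $\varepsilon^3$. By Fubini, the same bound holds for some fixed potential outside $\cA$. Markov's inequality shows that $R$ is $\varepsilon$-insulating.
\end{proof}

\appendix
\section{Auxiliary lemmas}\label{app:aux}
The first lemma is the weak $L^1$ bound for resolvents of dissipative operators. The form below is obtained by applying that bound to the Schur complement on the range of $\Gamma$.

\begin{lemma}[{\cite[Lemma 3.1]{AENSS}}]\label{lem:weak}
Let $\sM$ and $\Gamma$ be matrices with $\im\sM\le0$ and $\Gamma\ge0$, such that $\sM+t\Gamma$ is invertible for some $t$. For all matrices $M_1,M_2$ and all $\lambda>0$,
\[
\big|\big\{t\in\R:\|M_1\sqrt\Gamma(\sM+t\Gamma)^{-1}\sqrt\Gamma M_2\|_\HS>\lambda\big\}\big|\le C\lambda^{-1}\|M_1\|_\HS\|M_2\|_\HS,
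\]
where $C$ is universal.
\end{lemma}

The second is the a priori bound of \cite{AM}.

\begin{lemma}\label{lem:apriori}
Suppose $\re\zeta_x$ and $\re\zeta_y$ have densities at most $C/(1+v^2)$, and are independent if $x\ne y$. Fix the rest of the absorbing potential. If $G$ exists almost surely, then $\E|G(x,y)|^{1/2}\le C$.
\end{lemma}
\begin{proof}
For $x=y$ use \eqref{eq:schur}. Otherwise write the two real parts as $t\pm r$. The joint density of $(t,r)$ is at most $C/(1+r^2)$, so Lemma \ref{lem:weak} in the variable $t$ gives $\PP[|G(x,y)|>\lambda]\le C/\lambda$. Only the Schur complement on $\{x,y\}$ is involved, so the proof also applies in infinite volume.
\end{proof}

The third is one-dimensional localization in fractional moment form.

\begin{lemma}[{\cite[Appendix]{Min}; see also \cite[Chapter 12]{AW}}]\label{lem:1d}
Let $\epsilon>0$, and let $h_r$ be the restriction of $J+V$ to $[-r,r]\subset\Z$, with $V$ independent and uniform on $[-\epsilon,\epsilon]$. There are $\alpha\in(0,1)$ and $C,c>0$, depending on $\epsilon$, such that $\E|(h_r-E')^{-1}(0,\pm r)|^\alpha\le Ce^{-cr}$ for all $r$ and all $|E'|\le2+\epsilon$.
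\end{lemma}

\section{From the resolvent estimate to localization}\label{app:loc}
The arguments here are those of \cite{ASFH} and \cite{Graf}. We include them because $\rho$ need not have compact support.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Keep the normalization of Section \ref{sec:site}, and put $\alpha=1/12$. For $z=E'+i\eta$ with $\eta>0$, let $G$, $G_L$ and $G_{\mathrm{out}}$ be the inverses of $J+V-z$ on $\Z^2$, $Q_L$ and $\Z^2\setminus Q_{L+1}$. Take a large $L$ from Theorem \ref{thm:res}. Lemma \ref{lem:apriori} provides uniform integrability, so there is $\eta_0\in(0,1)$ such that $\E|G_L(0,a)|^\alpha\le2L^{-10}$ whenever $|a|=L$ and $|E'|,\eta\le\eta_0$.

By \eqref{eq:ass}, $\E|V_x-\xi|^{\pm4\alpha}\le C(1+|\xi|)^{\pm4\alpha}$ for all $\xi\in\C$. Hence every M\"obius function $\varphi$ of $V_x$ satisfies $\E|\varphi|^{2\alpha}\le C(\E|\varphi|^\alpha)^2$. By Minkowski's inequality, the same holds for functions of two sites that are M\"obius in each. Using Cauchy--Schwarz in $V_b,V_{b'}$ and Lemma \ref{lem:apriori}, we obtain
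\begin{equation}\label{eq:dec}
\E\big[|G_{\mathrm{out}}(b,b')|^\alpha|G(x,y)|^\alpha\big]\le C\,\E|G(x,y)|^\alpha .
\end{equation}

Let $|y|>L+2$. The resolvent identity gives
\[
G(0,y)=\sum G_L(0,a)\,G(a',b)\,G_{\mathrm{out}}(b',y),
\]
where $(a,a')$ and $(b,b')$ run over the edges leaving $Q_L$ and $Q_{L+1}$ respectively. The first and last factors are independent, and do not depend on $V_{a'},V_b$. So Lemma \ref{lem:apriori} removes the middle factor. Expanding $G_{\mathrm{out}}$ once more in terms of $G$, and using \eqref{eq:dec}, we get
\[
\E|G(0,y)|^\alpha\le CL^{3}\cdot L^{-10}\max_{|x|\le L+2}\E|G(x,y)|^\alpha\le\tfrac12\max_{|x|\le L+2}\E|G(x,y)|^\alpha .
\]
Translation invariance and iteration give $\E|G(x,y)|^\alpha\le Ce^{-c|x-y|}$, uniformly for $|E'|,\eta\le\eta_0$.

Next write $G(x,y)=\psi(y)/(V_x-w)$, with $w$ independent of $V_x$ and $\im w=\eta\|\psi\|^2\ge\eta$. By \eqref{eq:ass}, the average of $\eta|G(x,y)|^2$ over $V_x$ is at most
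\[
\frac{C\eta|\psi(y)|^2(1+\im w)}{\im w\,|w+i|^2}\le C\min\Big\{1,\frac{|\psi(y)|^2}{|w+i|^2}\Big\}.
\]
This is at most $C$ times the average of $|G(x,y)|^\alpha$. So $\eta\,\E|G(x,y)|^2\le Ce^{-c|x-y|}$.

The total variation on $(-\eta_0,\eta_0)$ of the spectral measure associated with $\delta_x,\delta_y$ is at most
\[
\liminf_{\eta\downarrow0}\frac\eta\pi\int_{-\eta_0}^{\eta_0}\sum_a|G(x,a)|\,|G(a,y)|\,dE' .
\]
By Fatou's lemma and Cauchy--Schwarz, its expectation is at most $Ce^{-c|x-y|}$. Every $E\in\mathcal O$ has such a neighborhood, and \eqref{eq:dyn} follows by compactness.

By the RAGE theorem, the spectrum in $\mathcal O$ is almost surely pure point. The same total variation bound shows that, almost surely, $\one_{\{E'\}}(H)\delta_x$ decays exponentially for all $x$ and all $E'\in\mathcal O$. These vectors span each eigenspace, and Gram--Schmidt preserves exponential decay. Finally, the countable set $\overline{\mathcal O}\setminus\mathcal O$ almost surely carries no spectral measure, since $\E\im G(x,x)\le\pi\|\rho\|_\infty$.
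\end{proof}

\end{document}
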